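\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\HH}{\mathcal H}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ol}{\overline}

\begin{document}

\title[No boundary singularities for $s$ close to $1$]{Nonlocal minimal surfaces have no boundary singularities when $s$ is close to $1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a nonlocal counterpart of the boundary regularity theorem of Hardt and Simon. It holds for $s$ close to $1$, in every dimension, and with no graphical assumption. Near each point where a $C^2$ exterior datum meets the boundary of the domain transversally, an $s$-minimal surface is smooth inside the domain, and it either sticks to the boundary or is tangent to the datum.

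The main step is a Bernstein theorem in the half-space: all minimizers with flat exterior datum are cylinders over planar subgraphs. We obtain it by sliding along screw motions, which do not preserve the order of the exterior data.

We also find how stickiness disappears as $s\nearrow1$. The surface turns along an explicit spiral, and the sticky region has size $q^{(2+o(1))/(1-s)}$, where $q$ is computed from the corner between the classical minimal surface and the datum.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$ and $s\in(0,1)$. Caffarelli, Roquejoffre and Savin \cite{CRS} defined the $s$-perimeter of a set $E\subseteq\R^n$ in an open set $U$ by
\[
\Per_s(E;U):=\frac12\iint_{\R^{2n}\setminus(U^c)^2}\frac{|\chi_E(x)-\chi_E(y)|}{|x-y|^{n+s}}\,dx\,dy .
\]
The set $E$ is \emph{$s$-minimal} in $U$ if this quantity is finite and cannot be lowered by changing $E$ inside $U$. Sets are identified up to measure zero. We write $\ol E$ for the support of the measure $\chi_E\,dx$, and $\partial E:=\ol E\cap\ol{E^c}$.

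Three parts of the existing theory are relevant here.
\begin{itemize}
\item \emph{Interior regularity.} Minimizers are smooth in the plane \cite{SV,BFV}, in $\R^3$ for small $s$ \cite{Tsi}, and up to dimension $7$ for $s$ close to $1$ \cite{CV13}. There are singular minimizers in $\R^8$ for every $s$ \cite{dPW}, and in $\R^7$ for small $s$ \cite{Pal}.
\item \emph{Stickiness.} A nonlocal minimal surface can run along the boundary of the domain before entering it \cite{DSV17,BLV}. It then detaches in a $C^{1,\frac{1+s}2}$ way \cite{CDS}. As $s\nearrow1$, minimizers converge to classical ones \cite{ADM,CV11,DPPP}, which do not stick in strictly convex domains.
\item \emph{Boundary behavior of graphs.} Dipierro, Savin and Valdinoci \cite{DSV20a} showed that a planar nonlocal minimal graph either jumps at the boundary or joins its datum differentiably, and that jumps are generic. For locally flat data, they proved the same alternative for graphs in $\R^3$ \cite{DSV20b} and then in all dimensions \cite{DSV26}.
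\end{itemize}

The last group of results depends on the graphical structure. In higher dimensions, for instance, one divides by the vertical component of the normal, which is a positive supersolution of the Jacobi equation. For classical minimizers no such structure is needed: by a theorem of Hardt and Simon \cite{HS}, which followed work of Allard \cite{All}, an area-minimizing hypersurface is regular near its boundary even in the dimensions in which it has interior singularities. Our first aim is a nonlocal theorem of this kind.

\medskip
We write points as $x=(x_1,x_2,z)$ with $z\in\R^{n-2}$, and denote by $(r,\theta)$ the polar coordinates of $(x_1,x_2)$. Let $\Omega$ (the domain) and $G$ (the datum) be open sets whose boundaries are $C^2$ in $B_1$ and cross transversally at the origin. In suitable coordinates their tangent half-spaces at the origin are
\[
\Pi:=\{x_1>0\}\qquad\text{and}\qquad P:=\{x_2<x_1\tan\omega\},\qquad\text{with } |\omega|<\pi/2 .
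\]
A \emph{local $s$-minimizer} is a set $E$ which is $s$-minimal in $\Omega\cap B_1$ and equals $G$ in $B_1\setminus\Omega$. The size of its sticky region is
\[
h(E):=\sup\big\{\rho\in[0,1]:\ |E\cap\Omega\cap B_\rho|=0\ \text{ or }\ |E^c\cap\Omega\cap B_\rho|=0\big\}.
\]

\begin{theorem}[Boundary regularity in every dimension]\label{REG}
For every $n\ge2$ and $\omega_0\in(0,\pi/2)$ there is $s_0=s_0(n,\omega_0)<1$ with the following property. Let $s\in(s_0,1)$, $|\omega|<\omega_0$, and let $E$ be a local $s$-minimizer. Then $\partial E\cap\Omega\cap B_\rho$ is a (possibly empty) $C^\infty$ hypersurface for some $\rho>0$. Moreover, exactly one of the following holds:
\begin{itemize}
\item[(i)] $E$ is sticky at the origin, that is, $h(E)>0$;
\item[(ii)] $\partial E$ is tangent to the datum, that is, $\dist(x,\partial P)=o(|x|)$ as $\partial E\ni x\to0$.
\end{itemize}
\end{theorem}

The proof rests on a rigidity result. We call $E$ an \emph{entire minimizer} if $E\setminus\Pi=P\setminus\Pi$ and $E$ is $s$-minimal in $\Pi\cap B_R$ for all $R>0$.

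\begin{theorem}[Bernstein theorem in the half-space]\label{BERN}
For every $n\ge2$ and $\omega_0\in(0,\pi/2)$ there is $s_0<1$ such that, if $s\in(s_0,1)$ and $|\omega|\le\omega_0$, every entire minimizer has the form $\{x_2<u(x_1)\}$ for some $u:\R\to[-\infty,+\infty]$.
\end{theorem}

We assume no homogeneity, smoothness, growth bound or graphical structure. In the whole space, by contrast, there are non-affine entire $s$-minimal graphs in $\R^9$ for every $s$ \cite{dPW}.

\medskip
Theorem~\ref{REG} leaves three possible directions in which the surface can leave the origin, whereas a classical minimal surface can leave in any direction. Our second aim is to reconcile the two pictures. For $\alpha\in[-\pi/2,\pi/2]$ consider the wedge
\[
W_\alpha:=\{\omega-\pi<\theta<\alpha\}.
\]
Thus $W_\omega=P$, while $W_{\pm\pi/2}$ are the two sticky configurations.

\begin{theorem}[The boundary layer and the size of the sticky region]\label{LAYER}
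Let $s_k\nearrow1$, and let $E_k$ be local $s_k$-minimizers, for the same $\Omega$ and $G$, converging in $L^1$ near the origin to a set $E_\infty$. Then $E_\infty/\rho$ converges in $L^1_{\rm loc}$ to a wedge $W_\alpha$ as $\rho\searrow0$. Suppose that $\alpha\ge\omega$, the other case being symmetric. Then, for every $\tau\in(0,1)$,
\begin{equation}\label{spiral}
\tau^{-\frac2{1-s_k}}E_k\to W_{\alpha(\tau)}\ \text{ in }L^1_{\rm loc},\quad\text{where}\quad
\sin\frac{\alpha(\tau)-\omega}2=\min\Big\{\frac1\tau\sin\frac{\alpha-\omega}2,\ \sin\frac{\pi/2-\omega}2\Big\}.
\end{equation}
Furthermore,
\begin{equation}\label{law}
\lim_{k\to\infty}h(E_k)^{\frac{1-s_k}2}=\frac{\sin\frac{\alpha-\omega}2}{\sin\frac{\pi/2-\omega}2}.
\end{equation}
\end{theorem}

In particular, $E_k$ is sticky for large $k$ whenever the classical limit forms a corner with the datum, and no perturbation of the datum is needed. For the graphs studied in \cite{DSV20a}, every term of \eqref{law} can be read off from the data.

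\begin{corollary}[The jump of planar graphs]\label{JUMP}
Let $v\in C^2(\R)$ be bounded, and let $u_s$ be the $s$-minimal graph over $(0,1)$ which equals $v$ outside $(0,1)$. Set $\omega:=\arctan v'(0)$ and $\alpha:=\arctan(v(1)-v(0))$, and suppose that $\alpha>\omega$. Then $u_s(0^+)>v(0)$ for $s$ close to $1$, and $\big(u_s(0^+)-v(0)\big)^{\frac{1-s}2}$ converges to the right-hand side of \eqref{law} as $s\nearrow1$.
\end{corollary}

These results have two limitations. The number $s_0$ comes from compactness, and we do not know whether Theorems~\ref{REG} and~\ref{BERN} hold for all $s\in(0,1)$. Also, we prove no rate in alternative (ii).

\medskip
To prove Theorem~\ref{BERN} one would like to slide $E$ vertically, but nothing provides a starting position. We use instead screw motions about axes parallel to the edge $\{r=0\}$. These move a part of the exterior datum in the wrong direction, so the maximum principle holds only with a loss. Near a contact point, however, the motion sweeps a definite volume in the right direction, and we show that this gain exceeds the loss.

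Contact points may be singular. A strict maximum principle at singular points was proved in \cite{DSV23}, but we need a quantitative version for sets which are not globally ordered. Our proof of it borrows the use of balls of variable radius from Caffarelli \cite{Caf}, and the use of nearest points to avoid singularities from Ilmanen \cite{Ilm}. The barrier behind Theorem~\ref{LAYER} refines the observation of \cite{DSV20a} that a boundary corner forces stickiness.

The paper is organized as follows. Section~\ref{S2} collects the blow-up tools, whose proofs are in Appendix~\ref{APP}. Section~\ref{S3} contains the inequality at contact points, and Section~\ref{S4} the proof of Theorem~\ref{BERN}. The barrier is built in Section~\ref{S5}. Theorems~\ref{REG} and~\ref{LAYER} are proved in Sections~\ref{S6} and~\ref{S7}.

\section{Boundary blow-up analysis}\label{S2}

From now on $s\ge3/4$, $\kappa:=1-s$ and $|\omega|\le\omega_0<\pi/2$. Unless otherwise stated, the positive constants $c$ and $C$ depend only on $n$ and $\omega_0$. We set
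\[
X^-:=\{x_1\le0,\ x_2\le x_1\tan\omega\},\qquad X^+:=\{x_1\le0,\ x_2\ge x_1\tan\omega\}.
\]
Taking complements and reflecting $x_2$ exchanges these two sets and changes the signs of $\omega$ and $\alpha$. This is the symmetry that we invoke below.

The nonlocal mean curvature is
\[
\HH_E(x):={\rm P.V.}\int_{\R^n}\frac{\chi_{E^c}(y)-\chi_E(y)}{|x-y|^{n+s}}\,dy.
\]
It exists in $(-\infty,+\infty]$ if $E$ has an exterior tangent ball at $x$, and in $[-\infty,+\infty)$ if $E$ has an interior one. We call $E$ a \emph{subsolution} in a ball if its $s$-perimeter in that ball is finite and does not decrease when a subset of the ball is removed from $E$. We call $E$ a \emph{supersolution} if $E^c$ is a subsolution. We will use three facts.

\begin{itemize}
\item[(F1)] If $E$ is a subsolution in $B_\rho(x)$ and $x\in\ol E$, then $|E\cap B_\rho(x)|\ge c\rho^n$. This is \cite[Theorem~4.1]{CRS}. For the independence of $c$ from $s$, see \cite{CV11} and Appendix~\ref{APP}.
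\item[(F2)] If $E$ is a subsolution near $x\in\partial E$ and has an exterior tangent ball at $x$, then $\HH_E(x)\le0$. If it is a supersolution and has an interior tangent ball, then $\HH_E(x)\ge0$. This is \cite[Theorem~5.1]{CRS}.
\item[(F3)] For a $C^2$ diffeomorphism $\Psi$ of $\R^n$ let $[\Psi]:=\sup\big(|D\Psi-I|+|D^2\Psi|\big)$. If $[\Psi]\le c$, $L:=D\Psi(p)$ and $\HH_{LE}(Lp)$ is finite, then
\[
\big|\HH_{\Psi(E)}(\Psi(p))-\HH_{LE}(Lp)\big|\le C[\Psi]/\kappa .
\]
\end{itemize}
To check (F3), pull both integrals back to $E$. At distance $t$ from $p$, the ratio of the two kernels is $1+O([\Psi]\min\{t,1\})$. The regions excised at scale $t$ in the two principal values differ by a shell whose contribution is $O(t^{1-s})$.

We call a pair $(E,\Phi)$ \emph{$\e$-admissible} if the following conditions hold: $\Phi$ is a $C^2$ diffeomorphism of $\R^n$ with $\Phi(0)=0$, $D\Phi(0)=I$ and $[\Phi]\le\e$; the set $E$ is $s$-minimal in $\Phi(\Pi\cap B_{1/\e})$; and $\Phi^{-1}(E)=P$ in $B_{1/\e}\setminus\Pi$. In this case $E$ is a subsolution near each point of $\Phi(B_{1/\e}\setminus X^-)$ and a supersolution near each point of $\Phi(B_{1/\e}\setminus X^+)$.

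An entire minimizer is $\e$-admissible for every $\e$, with $\Phi$ the identity. If $E$ is a local $s$-minimizer and $\rho$ is small, then $E/\rho$ is $O(\sqrt\rho)$-admissible. Indeed, it suffices to straighten $\partial\Omega$ and $\partial G$ simultaneously, rescale, and interpolate with the identity at distance $\rho^{-1/2}$. The same holds at nearby points of $\partial\Omega\cap\partial G$, with uniform constants.

\begin{lemma}\label{COMP}
Let $(E_k,\Phi_k)$ be $\e_k$-admissible with parameters $s_k$ and $\omega_k$, where $\e_k\to0$ and $\omega_k\to\omega$. Assume that either $s_k=s$ for all $k$, or $s_k\to1$. Then a subsequence converges in $L^1_{\rm loc}$ to a set $E$. In the first case $E$ is an entire minimizer, and in the second case $E=W_\alpha$ for some $\alpha\in[-\pi/2,\pi/2]$.

Along this subsequence, limits of points of $\ol{E_k}$ lie in $\ol E$, and limits of points of $\ol{E_k^c}$ lie in $\ol{E^c}$.
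\end{lemma}

\begin{lemma}\label{MONO}
Let $E$ be an entire minimizer. All subsequential limits of $E/\rho$, as $\rho\to0$ or $\rho\to\infty$, are cones. If $P$ is such a limit both at $0$ and at $\infty$, then $E=P$.
\end{lemma}

\section{A weak Harnack inequality at contact points}\label{S3}

The next result requires no regularity of the two sets.

\begin{lemma}\label{HARN}
Let $F,F'\subseteq\R^n$ satisfy the following conditions.
\begin{itemize}
\item[(a)] We have $0\in\ol F\cap\ol{(F')^c}$. Near every point of $\ol F\cap\ol{(F')^c}\cap\ol{B_1}$, the set $F$ is a subsolution and $F'$ is a supersolution.
\item[(b)] There are images $F_j$ of $F'$, under rigid motions tending to the identity, such that $\ol F\cap\ol{F_j^c}\cap B_3=\varnothing$.
\end{itemize}
Then, with $C$ depending only on $n$,
\[
|(F'\setminus F)\cap B_2|\le C\int_{F\setminus F'}\frac{dy}{|y|^{n+s}}.
\]
\end{lemma}

\begin{proof}
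Let $\eta(x):=1-|x|^2$ and
\[
\delta=\delta_j:=\min_{x\in\ol F\cap B_1}\frac{\dist(x,\ol{F_j^c})}{\eta(x)^2}.
\]
By (b), the numerator is bounded below on $\ol F\cap\ol{B_1}$. Hence the minimum is positive and is attained at some $p\in B_1$. Testing with $x=0$ shows that $\delta_j\to0$. Set $\varrho:=\delta\eta^2$, and let $q=p+\varrho(p)e$, with $|e|=1$, be a point of $\ol{F_j^c}$ nearest to $p$.

The ball $B_{\varrho(p)}(p)$ is an interior tangent ball to $F_j$ at $q$. Also, $\ol F$ does not meet the set $\{x\in B_1:|x-q|<\varrho(x)\}$. The boundary of this set passes through $p$, and it is smooth there because $|\nabla\varrho|\le4\delta$. Thus $F$ has an exterior tangent ball at $p$. As $j\to\infty$, the points $p$ and $q$ approach $\ol F\cap\ol{(F')^c}\cap\ol{B_1}$. So (a) and (F2) give, for large $j$,
\begin{equation}\label{EL}
-\infty<\HH_F(p)\le0\le\HH_{F_j}(q)<+\infty.
\end{equation}

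We now move $p$ to $q$ by a map which is conformal at $p$ and keeps $F$ inside $F_j$. Let $\eta_0:=\eta(p)$, so that $|\nabla\varrho(p)|\le4\delta\eta_0$. Choose a positive multiple $Q$ of a rotation with
\[
Q^{\rm T}e=e+\nabla\varrho(p)\qquad\text{and}\qquad|Q-I|\le C\delta\eta_0,
\]
and let $V(x):=\varrho(p)e+(Q-I)(x-p)$. For a small $c$, the ball $B_{c\eta_0}(p)$ lies in $B_1$, and $\varrho(p)/2\le|V|\le2\varrho(p)$ on it. The functions $|V|$ and $\varrho$ have the same value and the same gradient at $p$. Fix $\zeta\in C_c^\infty(B_c)$ with $\zeta(0)=1$ and $0\le\zeta<1$ elsewhere, and define
\[
\Psi(x):=x+\zeta\Big(\frac{x-p}{\eta_0}\Big)\,\varrho(x)\,\frac{V(x)}{|V(x)|}.
\]
Then $\Psi(p)=q$ and $D\Psi(p)=Q$. On $B_{c\eta_0}(p)$, for $i\le2$, we have $|D^i\varrho|\le C\delta\eta_0^{2-i}$, while the $i$-th derivatives of the other two factors are $O(\eta_0^{-i})$. Hence $[\Psi]\le C\delta$, and $\Psi$ is a diffeomorphism equal to the identity outside $B_1$. In particular $q\in B_1$.

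Since $|\Psi(x)-x|<\varrho(x)$ in $B_1\setminus\{p\}$, the definition of $\delta$ and (b) give $\Psi(F)\cap B_3\subseteq F_j$. Since $Q$ is conformal, (F3) and \eqref{EL} give $\HH_{\Psi(F)}(q)\le C\delta/\kappa$. Subtracting $\HH_{F_j}(q)\ge0$, we obtain
\[
\int_{F_j\setminus\Psi(F)}\frac{dy}{|y-q|^{n+s}}\le\int_{(F\setminus F_j)\setminus B_3}\frac{dy}{|y-q|^{n+s}}+\frac{C\delta}\kappa .
\]
We have $|y-q|\le3$ in $B_2$, and $|y-q|\ge2|y|/3$ outside $B_3$. The claim follows by letting $j\to\infty$.
\end{proof}

\section{Sliding along screw motions, and proof of Theorem~\ref{BERN}}\label{S4}

For $a,b\ge0$ and $\lambda\in\R^{n-2}$, define the rigid motion $g=g_{a,b,\lambda}$ by declaring that $x=g(y)$ when
\begin{equation}\label{motion}
x_1-y_1=-a(x_2+y_2),\qquad x_2-y_2=a(x_1+y_1)+b,\qquad z(x)-z(y)=\lambda .
\end{equation}
For $a>0$, it rotates the first two coordinates by the angle $2\arctan a$ about the point $(-b/(2a),0)$, and translates the others by $\lambda$. For $a=0$, it is the translation by $(0,b,\lambda)$. In all cases $r(y)\le r(x)+b$. Setting $N(x):=x_2-x_1\tan\omega$, we deduce that
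\begin{equation}\label{N}
N(x)-N(y)=b+O\big(a(r(x)+b)\big).
\end{equation}

\begin{lemma}\label{GEO}
Let $0<a\le c$ and $x=g(y)$, with $r(x)+b>0$.
\begin{itemize}
\item[(i)] If $x\in\ol\Pi$, then $y\notin X^+$. If $y\in\ol\Pi$, then $x\notin X^-$.
\item[(ii)] If $x,y\in\ol\Pi$, then $\theta(x)>\theta(y)$, the angles being taken in $[-\pi/2,\pi/2]$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $x_1\ge0$ and $y\in X^+$. Eliminating $x_2$ from \eqref{motion}, we get
\[
(1+a^2)x_1+(1-a^2)|y_1|+ab=-2ay_2\le2a\tan\omega_0\,|y_1|.
\]
For small $a$ this forces $x_1=y_1=b=0$ and then $y_2=x_2=0$, which is excluded. If $y_1\ge0$ and $x\in X^-$, we argue in the same way from $(1+a^2)y_1+(1-a^2)|x_1|+ab=2ax_2$. This proves (i).

In case (ii), part (i) shows that $r(x)$ and $r(y)$ are positive, and that $\theta(x)>-\pi/2$. With $m:=(x+y)/2$, we compute
\[
y_1x_2-y_2x_1=2a\,r(m)^2+bm_1.
\]
If $r(m)>0$, this is positive and (ii) follows. If $r(m)=0$, the two angles differ by $\pi$, so that $\theta(x)=\pi/2=-\theta(y)$.
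\end{proof}

Let $E$ be an entire minimizer and $0<a\le c$. A \emph{contact} for $(E,g)$ is a point
\[
x\in\ol E\cap g(\ol{E^c})\cap\ol\Pi\qquad\text{with}\qquad r(x)+b>0.
\]
Recall that $\ol E\subseteq\ol\Pi\cup X^-$ and $\ol{E^c}\subseteq\ol\Pi\cup X^+$. At a contact, Lemma~\ref{GEO}(i) gives $g^{-1}(x)\notin X^+$, hence $g^{-1}(x)\in\ol\Pi$, hence $x\notin X^-$. Therefore
\begin{equation}\label{subsuper}
\text{near a contact, $E$ is a subsolution and $g(E)$ is a supersolution.}
\end{equation}
A wedge $W_\alpha$ has no contacts, since a contact would satisfy $\theta(x)\le\alpha\le\theta(g^{-1}(x))$, against Lemma~\ref{GEO}(ii).

Suppose now that $x=g(y)\in\ol E\cap g(\ol{E^c})$ is not a contact. Then $x\in X^-$ and $y\in X^+$: this is clear if $r(x)+b=0$, and otherwise it follows from Lemma~\ref{GEO}(i). So $N(x)\le0\le N(y)$, and \eqref{N} shows that
\begin{equation}\label{lossset}
x\in\mathcal L_{a,b}:=\{x_1\le0,\ b+|N|\le Car\}.
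\end{equation}

Dilations and translations in $z$ preserve the class of entire minimizers. A dilation leaves $a$ unchanged and multiplies $b$ and $\lambda$ by the same factor. Thus any contact can be \emph{normalized} so that
\begin{equation}\label{norm}
z(x)=0\qquad\text{and}\qquad r(x)+b/a=1.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{BERN}]
We will fix a small $\rho$, and then $a_0$ and $\e$ small in terms of $\rho$, all depending only on $n$ and $\omega_0$. By Lemma~\ref{COMP}, we can then choose $s_0$ so that every entire minimizer with $s>s_0$ has these two properties:
\begin{itemize}
\item[(A)] For some $\alpha$ we have $|(E\triangle W_\alpha)\cap B_4|\le\e$, and the sets $\ol E\cap B_4$ and $\ol{E^c}\cap B_4$ lie within distance $\e$ of $W_\alpha$ and $W_\alpha^c$, respectively.
\item[(B)] There is no contact with $a=a_0$ and $\lambda=0$.
\end{itemize}
Indeed, if (B) failed along a sequence $s_k\to1$, normalized contacts would converge to a contact for a wedge.

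Fix $s>s_0$ and $\omega$. We prove, by induction on $M=0,1,2,\dots$, that all entire minimizers satisfy
\begin{equation}\label{PM}
E\subseteq E+(0,b,\lambda)\qquad\text{whenever } b\ge0\text{ and }|\lambda|\le Mb.
\end{equation}
This implies the theorem. In fact, $M=0$ says that $E$ is a subgraph. Using all $M$, and letting $b\to0$ with $\lambda$ fixed, we see that $E$ is invariant under translations in $z$.

Let $M\ge0$. If $M\ge1$, assume \eqref{PM} for $M-1$. Consider the motions with
\begin{equation}\label{family}
0<a\le a_0,\qquad b\ge0,\qquad|\lambda|\le Mb\,(1-a/a_0).
\end{equation}
It suffices to show that none of them has a contact with any entire minimizer. Then $E\cap\Pi\subseteq g(E)$, and letting $a\to0$ gives \eqref{PM} in $\Pi$. Outside $\Pi$ the inclusion is obvious.

\smallskip\noindent\emph{Step 1: an extremal contact.}
Suppose that contacts exist. Take the supremum of $a$ over all entire minimizers and all motions \eqref{family} which have one. By \eqref{norm} and Lemma~\ref{COMP}, it is attained by some $E$ and $g=g_{a,b,\lambda}$, with a normalized contact $x=g(y)$. By (B), $a<a_0$.

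Take $a_j\searrow a$ with $a_j>a$, and set $\lambda_j:=\lambda(a_0-a_j)/(a_0-a)$. The motions $g_j:=g_{a_j,b,\lambda_j}$ satisfy \eqref{family}, so they have no contacts. By \eqref{lossset}, for large $j$,
\begin{equation}\label{sep}
\ol E\cap g_j(\ol{E^c})\subseteq\mathcal L:=\mathcal L_{2a,b},\qquad\text{and hence}\qquad E\setminus g(E)\subseteq\mathcal L .
\end{equation}

\smallskip\noindent\emph{Step 2: the loss.}
A point $p\in\mathcal L$ lies within an angle $Ca$ of the half-hyperplane $\{\theta=\omega-\pi\}$, and satisfies $r(p)\ge cb/a$. Since $x\in\ol\Pi$, we deduce from \eqref{norm} that
\[
|(p_1,p_2)-(x_1,x_2)|\ge c\big(r(p)+r(x)\big)\ge c\big(r(p)+1\big).
\]
Thus $B_{3\rho}(x)$ does not meet $\mathcal L$ if $\rho$ is small. Integrating first in $z$, we also get
\[
\int_{\mathcal L}\frac{dp}{|p-x|^{n+s}}\le C\int_0^\infty\frac{a\,r\,dr}{(1+r)^{2+s}}\le Ca .
\]
By \eqref{subsuper}, \eqref{lossset} and \eqref{sep}, Lemma~\ref{HARN} applies to $(E-x)/\rho$ and $(g(E)-x)/\rho$. It gives
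\begin{equation}\label{loss}
|(g(E)\setminus E)\cap B_{2\rho}(x)|\le C_1\,a\,\rho^{n+s}.
\end{equation}

\smallskip\noindent\emph{Step 3: the gain.}
We claim that, if $a_0$ and $\e$ are small in terms of $\rho$, then
\begin{equation}\label{gain}
|(g(E)\setminus E)\cap B_{2\rho}(x)|\ge c_1\,a\,\rho^{n}.
\end{equation}
The constants $c_1$ and $C_1$ depend only on $n$ and $\omega_0$, and no smallness condition depends on $M$. Since $s\ge3/4$, the bounds \eqref{loss} and \eqref{gain} are incompatible for small $\rho$. So the claim completes the proof.

Suppose first that $r(x)\le\rho$. In this case the gain comes from the datum. By \eqref{norm}, we have $a/2\le b\le a$ and $B_\rho\subseteq B_{2\rho}(x)$. The set
\[
U:=\big\{p\in B_\rho:\ p_1<-\tfrac12\rho\cos\omega_0,\ 0<N(p)<a/4\big\}
\]
lies in $E^c$ and has measure at least $ca\rho^{n-1}$. If $p\in U$, then $g^{-1}(p)$ has negative first coordinate, and \eqref{N} gives
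\[
N(g^{-1}(p))\le a/4-a/2+Ca(\rho+a)<0.
\]
Hence $U\subseteq g(E)$, and \eqref{gain} follows.

Suppose now that $r(x)>\rho$. We use the inductive assumption to remove most of the translation from $g$. Set
\[
\begin{array}{lll}
v:=0,& w:=(0,b/a,0)&\quad\text{if }M=0,\\[2pt]
v:=\big(0,b,\tfrac{M-1}M\lambda\big),& w:=\big(0,0,\tfrac{\lambda}{Ma}\big)&\quad\text{if }M\ge1.
\end{array}
\]
In both cases $|w|\le1$ and $E\subseteq E+v$. Consequently, the motion $\tilde g(p):=g(p-v)$ satisfies $\tilde g(E)\subseteq g(E)$, and $\tilde g^{-1}(x)=y+v\in\ol{E^c}$. Moreover, in $B_4$,
\[
\tilde g(p)=p+aY(p)+O(a^2),\qquad\text{where }Y(p):=(-2p_2,2p_1,0)+w .
\]
Applying (A) to $x$ and $y+v$, we find that $\dist(x,\partial W_\alpha)\le\e+Ca$.

Since $x\in\ol\Pi$ and $r(x)>\rho$, a ball $B_{c\rho}(x)$ meets $\partial W_\alpha$ only in the face $\{\theta=\alpha\}$, at points with $r\ge\rho/2$. There the outer normal is $\nu=(-\sin\alpha,\cos\alpha,0)$, and $Y\cdot\nu=2r+w\cdot\nu\ge\rho$. Let $\phi\in C_c^\infty(B_{c\rho}(x),[0,1])$ be a standard cutoff, equal to $1$ on $B_{c\rho/2}(x)$. Using (A) and $\operatorname{div}Y=0$, we conclude that
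\begin{align*}
|(g(E)\setminus E)\cap B_{2\rho}(x)|&\ge\int\phi\,(\chi_{\tilde g(E)}-\chi_E)=\int_E(\phi\circ\tilde g-\phi)\\
&\ge a\int_{W_\alpha}Y\cdot\nabla\phi-C(\rho)\,a(\e+a)\\
&=a\int_{\partial W_\alpha}\phi\,Y\cdot\nu-C(\rho)\,a(\e+a)\ \ge\ c\,a\rho^n-C(\rho)\,a(\e+a_0).
\end{align*}
This proves \eqref{gain}.
\end{proof}

\section{A spiral-like barrier}\label{S5}

A corner creates nonlocal curvature of order one at unit distance. When $s$ is close to $1$, a bending of order $\kappa=1-s$ is enough to balance it. This suggests a barrier whose angle is a function of
\[
T:=\kappa\log(1/r).
\]
We call \emph{profile} a smooth function $\Theta:[-1,\infty)\to(\omega-\pi,\pi/2]$ with three properties: $\Theta(0)<\pi/2$; for large $T$ it equals a constant $\Theta_\infty$, with $\Theta_\infty=\pi/2$ or $\Theta_\infty<-\pi/2$; and
\[
\Theta'<\tan\frac{\Theta-\omega}2\qquad\text{wherever }\Theta\ge-\frac\pi2 .
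\]
By compactness, there is $c_0>0$ such that
\begin{equation}\label{prof}
\Theta'\le\tan\frac{\Theta-\omega}2-c_0\qquad\text{wherever }\Theta\ge-\frac\pi2-c_0 .
\end{equation}
In this section, constants may also depend on $\Theta$ and $c_0$. For small $\mu>0$ and $\delta\in(0,\kappa]$, set
\[
\vartheta(r):=\Theta(T)+\mu\sqrt r\,\Big(\frac\pi2-\Theta(T)\Big)-\delta\qquad\text{for }r\le4,
\]
and $\vartheta(r):=\vartheta(4)$ for $r>4$. Note that $\vartheta\le\pi/2-\delta$. The barrier is
\[
S:=\{\omega-\pi<\theta<\vartheta(r)\}.
\]

\begin{lemma}\label{BARR}
There is $\bar c>0$ such that, if $\kappa,\mu\le\bar c$ and $[\Psi]\le\bar c\mu$, then
\[
\HH_{\Psi(S)}(\Psi(p))\le-\bar c\mu/\kappa\qquad\text{for all }p\in\partial S\cap\ol\Pi\text{ with }0<r(p)\le1.
\]
\end{lemma}

\begin{proof}
Let $r:=r(p)$, $\beta:=\vartheta(r)$, $\sigma:=\kappa+\mu\sqrt r$ and $\e:=[\Psi]$. Dots denote derivatives with respect to $\log r$. On $[r/2,2r]$, the first three such derivatives of $\vartheta$ are $O(\sigma)$. At $r$ we have
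\[
\dot\vartheta+\ddot\vartheta=-\kappa\Theta'+\frac34\mu\sqrt r\Big(\frac\pi2-\Theta\Big)+O(\kappa\sigma).
\]
Since $\beta\ge-\pi/2$, we can use \eqref{prof}. Since also $\beta\ge\Theta-\kappa$, we obtain
\begin{equation}\label{D}
D:=\frac{\dot\vartheta+\ddot\vartheta}\kappa+\tan\frac{\beta-\omega}2\ \ge\ \frac{c_0}2+\frac{3\mu\sqrt r}{4\kappa}\Big(\frac\pi2-\Theta\Big)\ \ge\ \frac{c\,\sigma}\kappa .
\end{equation}
The last inequality is clear if $\sqrt r\le\kappa$. Otherwise $0\le T\le2\kappa|\log\kappa|$, and then $\pi/2-\Theta(T)\ge c$.

With $L:=D\Psi(p)$, we claim that
\begin{equation}\label{expand}
r^s\,\HH_{LS}(Lp)=-2c_{n,s}D+O\big((\e+\sigma)\sigma/\kappa\big),
\end{equation}
where $c\le c_{n,s}\le C$. To see this, pull the integral back by $L$ and integrate in $z$. We obtain the curvature of the planar section of $S$ with respect to an even kernel, homogeneous of degree $-2-s$, of the form $c_{n,s}|\xi|^{-2-s}(1+O(\e))$. Now dilate by $1/r$, so that $p$ lies on the unit circle, and compare the set with $W_\beta$.

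For $W_\beta$, the tangent half-plane contributes nothing, because the kernel is even. What remains is the sector between the angles $\omega-\pi$ and $\beta-\pi$. Since $|\beta-\omega|\le\pi/2+\omega_0$, this sector stays away from $p$. Up to an error $O(\e+\kappa)$, its contribution is
\[
-2c_{n,s}\int_0^{\beta-\omega}\!\!\int_0^\infty\frac{\varrho\,d\varrho\,d\varphi}{(1+\varrho^2+2\varrho\cos\varphi)^{3/2}}
=-2c_{n,s}\int_0^{\beta-\omega}\frac{d\varphi}{1+\cos\varphi}=-2c_{n,s}\tan\frac{\beta-\omega}2 .
\]

Next, take coordinates $\xi$ centered at $p$ in which $W_\beta$ is locally $\{\xi_2<0\}$, and fix a small square $(-c,c)^2$. Outside it, the difference between the two sets contributes $O(\sigma)$, because $s\ge3/4$ and
\[
|\vartheta(r\varrho)-\vartheta(r)|\le C\sigma\big(|\log\varrho|+\sqrt\varrho\big)\qquad\text{for all }\varrho>0.
\]
Inside the square, the boundary of the set is the curve $\varrho\mapsto(\varrho\cos\psi-1,\varrho\sin\psi)$, where $\psi=\vartheta(r\varrho)-\beta$. So the set is $\{\xi_2<f(\xi_1)\}$, with
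\[
f(0)=0,\qquad \|f\|_{C^3}\le C\sigma,\qquad f''(0)=\dot\vartheta+\ddot\vartheta+O(\sigma^2).
\]
The region between the axis and the tangent line of $f$ contributes nothing, again because the kernel is even. The region between the tangent line and the graph contributes
\[
-c_{n,s}\int_{-c}^c\frac{f''(0)\xi_1^2+O(\sigma|\xi_1|^3)}{|\xi_1|^{2+s}}\big(1+O(\e+\sigma)\big)\,d\xi_1
=-\frac{2c_{n,s}f''(0)}\kappa+O\Big(\frac{(\e+\sigma)\sigma}\kappa\Big).
\]
Adding these terms and using $\sigma\ge\kappa$, we obtain \eqref{expand}.

By \eqref{D} and \eqref{expand}, $\HH_{LS}(Lp)\le-c\,r^{-s}\sigma/\kappa\le-c\mu/\kappa$. The result now follows from (F3).
\end{proof}

\begin{proposition}\label{TRAP}
Let $\alpha\in(-\pi/2,\pi/2]$, and let $\Theta$ be a profile with $\Theta(0)<\alpha$. There are $\gamma,\e\in(0,1)$ with the following property. Let $\kappa\le\e$, let $(E,\Phi)$ be $\e$-admissible, and set $\tilde E:=\Phi^{-1}(E)$. Suppose that $\ol{\tilde E^c}\cap B_{10}$ lies within distance $\e$ of $W_\alpha^c$. Then
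\begin{equation}\label{trap}
\tilde E\supseteq\Big\{x-\gamma|z|^2e_2:\ r<1,\ |z|<1,\ \omega-\pi<\theta<\Theta\big(\kappa\log(1/r)\big)\Big\}.
\end{equation}
\end{proposition}

\begin{proof}
We choose $\mu$ small, then $\gamma\ll\mu$, and then $\e\ll\gamma$. Constants may now depend on $\alpha$ too. Let
\[
\mathcal Q:=\{r\le2,\ |z|\le2\},\qquad Z:=\ol{S\cap\Pi}\cap\mathcal Q,\qquad\Lambda_t(x):=x-\big(t+\gamma q(z)\big)e_2,
\]
where $t\in(0,1]$, and $q\ge0$ is a fixed smooth function with compact support, equal to $|z|^2$ for $|z|\le2$. We claim that
\begin{equation}\label{notouch}
\Lambda_t(Z)\cap\ol{\tilde E^c}=\varnothing\qquad\text{for all }t\in(0,1].
\end{equation}
Since $\Lambda_t(S\setminus\Pi)\subseteq X^-$, the inclusion \eqref{trap} then follows by letting $t\to0$ and $\delta\to0$.

Fix $\alpha'<\alpha$ larger than both $\Theta(0)$ and $-\pi/2$. If $\mu$ and $\kappa$ are small, then $\vartheta\le\alpha'$ on $[\kappa,2]$. So $Z$ lies within distance $\kappa$ of the sector $\{-\pi/2\le\theta\le\alpha'\}$. This sector has opening less than $\pi$, contains $-e_2$, and is separated from $W_\alpha^c$ by a positive angle. Hence
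\[
\dist(\Lambda_t(x),W_\alpha^c)\ge c\big(r+t+\gamma|z|^2\big)-C\kappa\qquad\text{for all }x\in Z.
\]
Thus, for $x\in Z$, the condition $\Lambda_t(x)\in\ol{\tilde E^c}$ implies $r+t+\gamma|z|^2\le C\e$. In particular, it implies $t<1$, $r<1$ and $|z|<1$.

Suppose that \eqref{notouch} fails. Take the largest $t$ for which it fails, and $x\in Z$ with $\Lambda_t(x)\in\ol{\tilde E^c}$. Set $\Psi:=\Phi\circ\Lambda_t$. Since $t<1$, we have $\Psi(S\cap\mathcal Q)\subseteq E$, and so $x\in\partial S$. The points of $Z\cap\partial\Pi$ have $x_2\le0$, because $\vartheta<\pi/2$. Hence $\Lambda_t(x)\notin X^+$, and $E$ is a supersolution near $\Psi(x)$.

If $r(x)>0$, then $\Psi(S)$ is $C^2$ near $\Psi(x)$, and $\Psi(S)\cap B_{1/2}(\Psi(x))\subseteq E$. By (F2) and Lemma~\ref{BARR},
\[
0\le\HH_E(\Psi(x))\le\HH_{\Psi(S)}(\Psi(x))+C\le-\bar c\mu/\kappa+C<0,
\]
which is absurd.

If $r(x)=0$, then $\Theta_\infty=\pi/2$, since otherwise $Z$ stays away from the edge. So, near $x$, the set $S$ contains a wedge of opening larger than $\pi$. It follows that $E$ has an interior tangent ball at $\Psi(x)$ and that $\HH_E(\Psi(x))=-\infty$. This also contradicts (F2).
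\end{proof}

\begin{corollary}\label{CLEAR}
There is $s_0(n,\omega_0)<1$ such that the following holds for $s>s_0$. If $E$ is a local $s$-minimizer and $E/\rho_j$ converges to $W_{\pi/2}$ or to $W_{-\pi/2}$ for some sequence $\rho_j\to0$, then $h(E)>0$.
\end{corollary}

\begin{proof}
By symmetry we may assume that the limit is $W_{\pi/2}$. Take a smooth nondecreasing $\Theta$ with
\[
\Theta\ge\frac{\pi/2+\omega_0}2,\qquad\Theta(0)<\frac\pi2=\Theta_\infty,\qquad\Theta'<\tan\frac{\pi/2-\omega_0}4.
\]
It is a profile for all $|\omega|\le\omega_0$, with the same $c_0$. Hence the number $\e$ given by Proposition~\ref{TRAP} for $\alpha=\pi/2$ depends only on $n$ and $\omega_0$. Let $s>1-\e$. By Lemma~\ref{COMP}, the proposition applies to $E/\rho_j$ for large $j$. The set on the right of \eqref{trap} contains the intersection of $\Pi$ with a ball centered at the origin.
\end{proof}

\section{Boundary regularity, and proof of Theorem~\ref{REG}}\label{S6}

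\begin{proof}[Proof of Theorem~\ref{REG}]
Take $s_0$ as in Theorem~\ref{BERN} and Corollary~\ref{CLEAR}. Let $\mathcal B$ be the family of all subsequential limits of $E/\rho$ as $\rho\to0$. It consists of entire minimizers, and it is closed under dilations and $L^1_{\rm loc}$ limits.

By Theorem~\ref{BERN}, any cone in $\mathcal B$ is a wedge $W_\alpha$. If $|\alpha|<\pi/2$, its nonlocal curvature vanishes on the face $\{\theta=\alpha\}$. Since the wedge contains, or is contained in, its tangent half-space at that face, this forces $\alpha=\omega$.

Suppose that $h(E)=0$. By Corollary~\ref{CLEAR}, the only cone in $\mathcal B$ is then $P$. Applying Lemma~\ref{MONO} to each element of $\mathcal B$, we obtain $\mathcal B=\{P\}$. The last statement of Lemma~\ref{COMP} now gives (ii). If instead $h(E)>0$, then $E/\rho$ converges to one of $W_{\pm\pi/2}$, and (ii) fails.

It remains to exclude a sequence of singular points $x_k\in\partial E\cap\Omega$ with $x_k\to0$. Let $d_k:=\dist(x_k,\partial\Omega)$, and let $y_k$ be a point of $\partial\Omega\cap\partial G$ nearest to $x_k$. We will show that a subsequence of $(E-x_k)/d_k$ converges to a set $F$ which has a half-space as a tangent cone at the origin. Then, by (F1), $\partial E$ is as flat as we wish in some ball centered at $x_k$ and contained in $\Omega$, for large $k$. Flat minimizers are smooth, by \cite[Theorem~6.1]{CRS} and \cite{BFV}, so this gives a contradiction.

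Suppose first that $|x_k-y_k|/d_k$ stays bounded. We apply Lemma~\ref{COMP} with centers $y_k$, and obtain a limit $F$ which is a translate of an entire minimizer. By Theorem~\ref{BERN}, its tangent cones at the origin are $s$-minimal cones which are invariant in $n-2$ directions. Their planar sections are $s$-minimal \cite[Theorem~10.1]{CRS}, and hence are half-planes \cite{SV}.

Suppose instead that $|x_k-y_k|/d_k\to\infty$ along a subsequence. Up to taking complements, the rescaled exterior data are eventually empty in any given ball. The proof of Lemma~\ref{COMP}, with $\varnothing$ in place of $P$, gives a nontrivial limit $F$ which lies in a half-space $\Pi'$ and is $s$-minimal in $\Pi'\cap B_R$ for all $R$. Let $F'$ be any set which equals $F$ outside $B_R$. By submodularity and the minimality of half-spaces,
\[
\Per_s(F'\cap\Pi';B_R)\le\Per_s(F';B_R)+\Per_s(\Pi';B_R)-\Per_s(F'\cup\Pi';B_R)\le\Per_s(F';B_R).
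\]
Thus $F$ is $s$-minimal in every ball. A nontrivial set with this property which lies in a half-space is itself a half-space, by \cite[Lemma~8.3]{DSeV} or \cite[Theorem~1.6]{CFL}.
\end{proof}

\section{Size of the sticky region, and proof of Theorem~\ref{LAYER}}\label{S7}

\begin{proof}[Proof of Theorem~\ref{LAYER}]
Let $\kappa_k:=1-s_k$ and take any sequence $\rho_j\to0$. Choose $k_j\to\infty$ so that, for all $k\ge k_j$, the set $E_k\triangle E_\infty$ has measure at most $\rho_j^n/j$ in a fixed neighborhood of the origin. Applying Lemma~\ref{COMP} to $E_{k_j}/\rho_j$ and passing to a subsequence, we find that $E_\infty/\rho_j\to W_\alpha$ for some $\alpha$. For now we do not assume that $\alpha\ge\omega$.

Then $E_{k_j'}/\rho_j\to W_\alpha$ for every choice of $k_j'\ge k_j$. By the last statement of Lemma~\ref{COMP}, given $\e>0$, there is therefore a fixed $\rho>0$ such that
\begin{equation}\label{ready}
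\text{$E_k/\rho$ satisfies the assumptions of Proposition~\ref{TRAP} for all large $k$.}
\end{equation}

Let $A(T)$ solve $A'=\tan\frac{A-\omega}2$, with $A(0)=\alpha$, up to the first time $T_*\in[0,\infty]$ at which $|A|=\pi/2$, and let $A$ be constant afterwards. Then
\begin{equation}\label{ODE}
\sin\frac{A(T)-\omega}2=e^{T/2}\sin\frac{\alpha-\omega}2\qquad\text{for }T\le T_*.
\end{equation}

Suppose that $\alpha>-\pi/2$. For small $\eta>0$, solve
\[
\Theta'=\tan\frac{\Theta-\omega}2-\eta,\qquad\Theta(0)=\alpha-\eta .
\]
If $\alpha>\omega$, the solution increases and reaches $\pi/2$ at a time which tends to $T_*$ as $\eta\to0$. We slow it down smoothly in a short interval around that time, so that it stops at $\pi/2$. If $\alpha\le\omega$, the solution decreases and crosses $-\pi/2$, and we stop it smoothly just after the crossing. In both cases we obtain profiles $\Theta_\eta$ with $\Theta_\eta(0)<\alpha$, and $\Theta_\eta(T)\to A(T)$ as $\eta\to0$ for every $T\ge0$.

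Fix $T>0$ and let $R_k:=e^{-T/\kappa_k}$. By \eqref{ready}, the inclusion \eqref{trap} holds for $E_k/\rho$ and $\Theta_\eta$ when $k$ is large. We dilate it by the factor $\rho/R_k\to\infty$. In the limit, the map $\Phi$ and the term $\gamma|z|^2$ disappear, while
\[
\kappa_k\log\frac{\rho}{rR_k}\to T\qquad\text{for every }r>0 .
\]
So every subsequential limit of $E_k/R_k$ contains $\{\omega-\pi<\theta<\Theta_\eta(T)\}$. Letting $\eta\to0$, we see that it contains $W_{A(T)}$. This is trivially true also for $\alpha=-\pi/2$. The symmetric argument gives the opposite inclusion, and thus
\begin{equation}\label{conv}
E_k/R_k\to W_{A(T)}\qquad\text{for every }T>0.
\end{equation}
The left-hand side does not involve $\rho_j$, and $A(T)\to\alpha$ as $T\to0$. Hence $\alpha$ does not depend on the sequence $\rho_j$, which proves the first claim. For $\alpha\ge\omega$, formulas \eqref{ODE} and \eqref{conv} give \eqref{spiral}, with $\tau=e^{-T/2}$.

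By \eqref{ODE}, the right-hand side of \eqref{law} equals $e^{-T_*/2}$. If $0<T<T_*$, both $W_{A(T)}$ and its complement have positive measure in $\Pi\cap B_1$. So \eqref{conv} gives $h(E_k)\le R_k$ for large $k$. Since also $h\le1$, the upper limit in \eqref{law} is at most $e^{-T_*/2}$.

If $T>T_*$, choose $\eta$ so that $\Theta_\eta=\pi/2$ on $[T,\infty)$. Then \eqref{trap} gives
\begin{equation}\label{full}
\Omega\cap B_{\rho R_k/4}\subseteq E_k\qquad\text{for large }k.
\end{equation}
Hence the lower limit in \eqref{law} is at least $e^{-T/2}$. Letting $T\searrow T_*$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{JUMP}]
We may assume that $v(0)=0$. The function $u_s$ is uniformly continuous in $(0,1)$ by \cite{DSV16}, and $|u_s|\le\sup|v|$ by comparison with half-planes. By \eqref{glue} below and the argument following it, as $s\nearrow1$ the subgraphs subconverge to a minimizer of the classical perimeter among the sets with the same datum outside the slab. The only such minimizer is bounded, over $(0,1)$, by the segment from $(0,0)$ to $(1,v(1))$. So Theorem~\ref{LAYER} applies with the stated $\alpha$, and $0<T_*<\infty$.

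For $T>T_*$, \eqref{full} gives $u_s(0^+)\ge\rho e^{-T/\kappa}/4$ when $s$ is close to $1$. For $0<T<T_*$ we have $A(T)<\pi/2$. The symmetric version of \eqref{trap} then shows that $\tilde E^c$ contains a neighborhood of the point $(0,e^{-T/\kappa})$, and so $u_s(0^+)\le2\rho e^{-T/\kappa}$. In both cases $\rho$ is independent of $s$, and the claim follows.
\end{proof}

\appendix
\section{Proofs of the statements in Section~\ref{S2}}\label{APP}

We first comment on the constant in (F1). Let $V(t):=|E\cap B_t(x)|$. The fractional Sobolev inequality, with the dependence on $s$ found in \cite{MS}, and the subsolution property give
\[
V(t)^{\frac{n-s}n}\le C\kappa\Per_s(E\cap B_t(x);\R^n)\le C\kappa\int_0^t\frac{V'(\tau)}{(t-\tau)^s}\,d\tau.
\]
Integrating in $t$, we get $\int_0^RV^{(n-s)/n}\,dt\le CR^{1-s}V(R)$, with $C$ independent of $s\in[3/4,1)$. This is the inequality iterated in \cite[Theorem~4.1]{CRS}.

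\begin{proof}[Proof of Lemma~\ref{COMP}]
We use a form of the gluing argument of \cite{ADM}. Let $\varphi$ be a radially nonincreasing Lipschitz function with compact support and values in $[0,1]$. Set
\[
\mathcal E_\varphi(F):=\kappa\iint\varphi(x)\frac{|\chi_F(x)-\chi_F(y)|}{|x-y|^{n+s}}\,dx\,dy,\qquad
m_\varphi(y):=\kappa\int\frac{|\varphi(x)-\varphi(y)|}{|x-y|^{n+s}}\,dx .
\]
Note that $m_\varphi(y)\le C(\varphi)(1+|y|)^{-n-3/4}$.

Let $E$ be $s$-minimal in an open set $U$ and have finite $s$-perimeter in a neighborhood of the support of $\varphi$. Let $F=E$ in $\{\varphi>0\}\setminus U$. The superlevel sets of $u:=\varphi\chi_F+(1-\varphi)\chi_E$ are competitors for $E$, and
\begin{align*}
|u(x)-u(y)|\le{}&\varphi(x)|\chi_F(x)-\chi_F(y)|+(1-\varphi(x))|\chi_E(x)-\chi_E(y)|\\
&+|\varphi(x)-\varphi(y)|\,\chi_{E\triangle F}(y).
\end{align*}
By the coarea formula and the minimality of $E$, it follows that
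\begin{equation}\label{glue}
\mathcal E_\varphi(E)\le\mathcal E_\varphi(F)+\int_{E\triangle F}m_\varphi .
\end{equation}

Applying \eqref{glue} to $E_k$ and to the image under $\Phi_k$ of the half-space of angle $\omega_k$, we see that $\mathcal E_\varphi(E_k)$ is bounded. So a subsequence converges in $L^1_{\rm loc}$ to a set $E$, with $E\setminus\Pi=P\setminus\Pi$. This follows from the compact Sobolev embedding if $s$ is fixed, and from \cite[Theorem~1]{ADM} if $s_k\to1$.

Let $x_k\in\ol{E_k}$ converge to $x$. If $x\in X^-$, then clearly $x\in\ol E$. Otherwise $E_k$ is a subsolution in a fixed ball around $x$, and $x\in\ol E$ by (F1). Complements are treated in the same way.

Now let $F\triangle E\subseteq\Pi\cap B_R$, where $F$ has locally finite $s$-perimeter (or locally finite perimeter, if $s_k\to1$). Let $L_k$ be the shear $x\mapsto x+(\tan\omega_k-\tan\omega)x_1e_2$. We apply \eqref{glue} to $E_k$ and $\Phi_k(L_kF)$, with $\varphi=1$ in $B_{R'}$ and $R'\ge2R$. The maps $\Phi_k\circ L_k$ tend to the identity, and their bi-Lipschitz constants tend to $1$. Also, $m_\varphi\le C\kappa(R')^{-s}$ in $B_R$.

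If $s$ is fixed, Fatou's lemma yields
\begin{equation}\label{energy}
\mathcal E_\varphi(E)\le\liminf_k\mathcal E_\varphi(E_k)\le\limsup_k\mathcal E_\varphi(E_k)\le\mathcal E_\varphi(F)+C(R')^{-s}|E\triangle F| .
\end{equation}
As $R'\to\infty$, the difference $\mathcal E_\varphi(E)-\mathcal E_\varphi(F)$ tends to $2\kappa\big(\Per_s(E;B_R)-\Per_s(F;B_R)\big)$. Hence $E$ is an entire minimizer.

If $s_k\to1$, then $\mathcal E_\varphi(F)\to c_n\int\varphi\,d|D\chi_F|$ by \cite{Dav}. Moreover, $\liminf_k\mathcal E_\varphi(E_k)\ge c_n\int\varphi\,d|D\chi_E|$, by the lower bound in \cite[Theorem~2]{ADM} applied in the balls $\{\varphi>t\}$. So $E$ minimizes the classical perimeter with respect to bounded perturbations contained in $\Pi$.

It remains to identify $E$ in this case. Let $\mathcal T$ be the boundary current of $E$ restricted to $\ol\Pi$. It has multiplicity one, and its boundary is the edge $\{r=0\}$. We claim that it is area-minimizing in $\R^n$. Indeed, projection onto $\ol\Pi$ does not increase mass. After projecting, a competitor is the boundary of $\chi_E+f$ restricted to $\ol\Pi$, where $f$ is an integer-valued $BV$ function with compact support in $\ol\Pi$. Replacing $\chi_E+f$ by the indicator of $\{\chi_E+f\ge1\}$ does not increase mass either, and gives an admissible perturbation of $E$.

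The tangent cones of $\mathcal T$, at the origin and at infinity, are currents of the same form. By \cite{HS}, near a smooth boundary of multiplicity one, an area-minimizing hypersurface is either a smooth manifold with boundary, or a smooth manifold carrying two consecutive positive multiplicities on the two sides of the boundary. The second case cannot occur for a current of multiplicity one. Hence these cones are half-hyperplanes, and $\mathcal T$ has density $1/2$ both at the origin and at infinity. By the boundary monotonicity formula \cite{All}, $\mathcal T$ is a cone, and so it is a half-hyperplane contained in $\ol\Pi$. That is, $E=W_\alpha$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{MONO}]
Let $U$ be the extension of $\chi_E-\chi_{E^c}$ to $\R^{n+1}_+$ used in \cite{CRS}, and let
\[
\Xi_E(\rho):=\rho^{s-n}\int_{B_\rho^+}x_{n+1}^{1-s}|\nabla U|^2.
\]
By \cite[Section~8]{CRS}, this quantity is nondecreasing, and it is constant only if $E$ is a cone. As observed in \cite[Appendix~A]{DSV20a}, that proof applies at a boundary point when the domain and the datum are cones, because its competitors are radial reparametrizations.

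Taking $F=E$ in \eqref{energy} shows that the localized energies converge along any convergent sequence of entire minimizers. As in \cite[Proposition~9.1]{CRS}, it follows that $\Xi$ converges too. Hence any limit of $E/\rho$ has constant $\Xi$, equal to $\Xi_E(0^+)$ or to $\Xi_E(\infty)$, and is a cone. If $P$ is a limit at both ends, these two values agree. Then $E$ is itself a cone, and $E=P$.
\end{proof}

\begin{thebibliography}{DSV20b}

\bibitem[All75]{All} W.~K. Allard, \emph{On the first variation of a varifold: boundary behavior}, Ann. of Math. 101 (1975).

\bibitem[ADM11]{ADM} L. Ambrosio, G. De Philippis, L. Martinazzi, \emph{Gamma-convergence of nonlocal perimeter functionals}, Manuscripta Math. 134 (2011).

\bibitem[BFV14]{BFV} B. Barrios, A. Figalli, E. Valdinoci, \emph{Bootstrap regularity for integro-differential operators and its application to nonlocal minimal surfaces}, Ann. Sc. Norm. Super. Pisa 13 (2014).

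\bibitem[BLV19]{BLV} C. Bucur, L. Lombardini, E. Valdinoci, \emph{Complete stickiness of nonlocal minimal surfaces for small values of the fractional parameter}, Ann. Inst. H. Poincar\'e C 36 (2019).

\bibitem[Caf87]{Caf} L. Caffarelli, \emph{A Harnack inequality approach to the regularity of free boundaries. I}, Rev. Mat. Iberoam. 3 (1987).

\bibitem[CDS16]{CDS} L. Caffarelli, D. De Silva, O. Savin, \emph{Obstacle-type problems for minimal surfaces}, Comm. Partial Differential Equations 41 (2016).

\bibitem[CRS10]{CRS} L. Caffarelli, J.-M. Roquejoffre, O. Savin, \emph{Nonlocal minimal surfaces}, Comm. Pure Appl. Math. 63 (2010).

\bibitem[CV11]{CV11} L. Caffarelli, E. Valdinoci, \emph{Uniform estimates and limiting arguments for nonlocal minimal surfaces}, Calc. Var. 41 (2011).

\bibitem[CV13]{CV13} L. Caffarelli, E. Valdinoci, \emph{Regularity properties of nonlocal minimal surfaces via limiting arguments}, Adv. Math. 248 (2013).

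\bibitem[CFL18]{CFL} M. Cozzi, A. Farina, L. Lombardini, \emph{Bernstein-Moser-type results for nonlocal minimal graphs}, arXiv:1807.05774.

\bibitem[D\'av02]{Dav} J. D\'avila, \emph{On an open question about functions of bounded variation}, Calc. Var. 15 (2002).

\bibitem[DPPP26]{DPPP} L. De Luca, G. Palatucci, M. Piccinini, M. Ponsiglione, \emph{Asymptotics of fractional perimeters and first-order selection of minimizers with prescribed exterior datum}, arXiv:2611.36066.

\bibitem[dPW26]{dPW} M. del Pino, J. Wei, \emph{Minimality of the Simons cone and entire minimal graphs for the fractional perimeter}, arXiv:2612.00928.

\bibitem[DSV16]{DSV16} S. Dipierro, O. Savin, E. Valdinoci, \emph{Graph properties for nonlocal minimal surfaces}, Calc. Var. 55 (2016).

\bibitem[DSV17]{DSV17} S. Dipierro, O. Savin, E. Valdinoci, \emph{Boundary behavior of nonlocal minimal surfaces}, J. Funct. Anal. 272 (2017).

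\bibitem[DSV20a]{DSV20a} S. Dipierro, O. Savin, E. Valdinoci, \emph{Nonlocal minimal graphs in the plane are generically sticky}, Comm. Math. Phys. 376 (2020).

\bibitem[DSV20b]{DSV20b} S. Dipierro, O. Savin, E. Valdinoci, \emph{Boundary properties of fractional objects: flexibility of linear equations and rigidity of minimal graphs}, J. Reine Angew. Math. 769 (2020).

\bibitem[DSV23]{DSV23} S. Dipierro, O. Savin, E. Valdinoci, \emph{A strict maximum principle for nonlocal minimal surfaces}, arXiv:2308.01697.

\bibitem[DSV26]{DSV26} S. Dipierro, O. Savin, E. Valdinoci, \emph{Regularity of the trace of nonlocal minimal graphs}, arXiv:2601.20484.

\bibitem[DSeV20]{DSeV} S. Dipierro, J. Serra, E. Valdinoci, \emph{Improvement of flatness for nonlocal phase transitions}, Amer. J. Math. 142 (2020).

\bibitem[HS79]{HS} R. Hardt, L. Simon, \emph{Boundary regularity and embedded solutions for the oriented Plateau problem}, Ann. of Math. 110 (1979).

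\bibitem[Ilm96]{Ilm} T. Ilmanen, \emph{A strong maximum principle for singular minimal hypersurfaces}, Calc. Var. 4 (1996).

\bibitem[MS02]{MS} V. Maz'ya, T. Shaposhnikova, \emph{On the Bourgain, Brezis, and Mironescu theorem concerning limiting embeddings of fractional Sobolev spaces}, J. Funct. Anal. 195 (2002).

\bibitem[Pal26]{Pal} G. Palatucci, \emph{A singular Lawson cone minimizing the fractional perimeter in dimension seven}, arXiv:2611.33496.

\bibitem[SV13]{SV} O. Savin, E. Valdinoci, \emph{Regularity of nonlocal minimal cones in dimension 2}, Calc. Var. 48 (2013).

\bibitem[Tsi26]{Tsi} R. Tsiamis, \emph{Stable $s$-minimal cones in $\R^3$ are flat for $s$ close to zero}, arXiv:2608.21340.

\end{thebibliography}

\end{document}
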